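\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

\title{Lines on smooth surfaces and Bogomolov's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex surface of degree $d\geq 4$ in $\PP^3$ contains fewer than $d(33d-61)/4$ lines. The proof rests on a quadratic inequality for large configurations of lines, obtained by modifying the symmetric square of the tangent bundle of $\PP^3$ along the lines.
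\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi(X)$ be the number of lines on a surface $X\subset\PP^3$ of degree $d$. For quartics its maximum is well understood. It equals $64$ for smooth complex quartics, as stated by Segre~\cite{segre} and proved by Rams and Sch\"utt~\cite{64lines}. In characteristic $2$ it equals $68$ if rational double points are allowed, by a theorem of Veniani~\cite{veniani}. These proofs rely on the genus~$1$ fibrations induced by the lines, which are not available in higher degree.

From now on the surfaces are smooth and complex. Salmon and Clebsch obtained $\Phi(X)\leq d(11d-24)$ from the flecnodal divisor. Segre lowered this to $(d-2)(11d-6)$, and Bauer and Rams~\cite{bauer-rams} proved
\[
\Phi(X)\leq 11d^2-30d+18.
\]
To our knowledge this is the best published bound for $d\geq6$. For quintics, Rams and Sch\"utt~\cite{quintics} showed that $\Phi(X)\leq127$, and Yu and Zhu~\cite{yu-zhu} found examples with $85$ lines. All these general bounds have leading coefficient $11$. Miyaoka's orbibundle inequality bounds the number of lines on complete intersections of higher codimension, but gives no bound for surfaces in $\PP^3$ (see \cite{miyaoka} and \cite[\S1]{bauer-rams}).

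We lower the leading coefficient to $33/4$.

\begin{theorem}\label{thm:main}
If $X\subset\PP^3$ is a smooth complex surface of degree $d\geq4$, then
\[
\Phi(X)<\frac{d(33d-61)}{4}.
\]
\end{theorem}

\begin{table}[ht]
\caption{Bounds for $\Phi(X)$. The examples are taken from \cite{boissiere-sarti,yu-zhu}.}
\label{tab:bounds}
\begin{tabular}{lrrrrr}
\toprule
$d$ & 6 & 8 & 10 & 12 & 20\\
\midrule
Bauer--Rams & 234 & 482 & 818 & 1242 & 3818\\
Theorem~\ref{thm:main} & 205 & 405 & 672 & 1004 & 2994\\
examples & 180 & 352 & 356 & 864 & 1600\\
\bottomrule
\end{tabular}
\end{table}

Under an additional hypothesis, Segre also stated the bound $d(7d-12)$, a number which is attained for $d=4,6,8,12$ (see \cite[\S6]{boissiere-sarti}). We do not reach this bound, and we do not expect Theorem~\ref{thm:main} to be sharp.

The main step is to show that many lines must have many points of intersection. The following inequality makes this precise.

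\begin{theorem}\label{thm:inequality}
Let $X\subset\PP^3$ be a smooth complex surface of degree $d\geq4$. Let $C=\sum a_\ell\,\ell$ be a combination of lines on $X$ with rational coefficients $0\leq a_\ell\leq1$. If $\sum a_\ell\geq\frac45d(9d-16)$, then
\[
\Big(\sum a_\ell\Big)^2\leq\frac{5d}{8}\Big(C^2+6(d-2)\sum a_\ell^2\Big).
\]
\end{theorem}

Modifying a bundle along curves with fractional weights is an idea used by Miyaoka~\cite{miyaoka} for the cotangent bundle of a surface, and by Panov~\cite{panov} for the tangent bundle of $\PP^2$ and a line arrangement. We apply it to the symmetric square of the tangent bundle of the ambient space, and we put all the weight on a subbundle of rank one. The required semistability then follows from the large number of lines.

Here is the plan of the paper.
\begin{description}
\item[Section~\ref{sec:lines}] We attach an order to each line, and bound the valency of the lines of small order.
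\item[Section~\ref{sec:square}] We count the lines whose tangent directions lie in a given subsheaf of the symmetric square.
\item[Section~\ref{sec:inequality}] We deduce Theorem~\ref{thm:inequality} from Bogomolov's inequality.
\item[Section~\ref{sec:main}] We combine it with the valency bounds to obtain Theorem~\ref{thm:main}.
\end{description}

\section{Lines on smooth surfaces}\label{sec:lines}

Throughout, $X\subset\PP^3$ is a smooth complex surface of degree $d\geq4$ with hyperplane class $H$. Since $K_X=(d-4)H$, every line $\ell\subset X$ has $\ell^2=2-d$, and $X$ is not covered by lines. The degree of a sheaf $F$ is $\deg F=c_1(F)\cdot H$. A non-zero section of a line bundle $M$ vanishes on at most $\deg M$ lines.

The second fundamental form is a map
\[
\II\colon S^2T_X\longrightarrow\OO_X(d).
\]
It vanishes at only finitely many points, because the Gauss map of $X$ is finite. Its isotropic directions are called \emph{asymptotic}.

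If $X$ is locally the graph $z=f(x,y)$, the \emph{flecnodal divisor} is defined by the resultant of the quadratic and the cubic Taylor forms of $f$. Since $X$ is not ruled, this resultant is not identically zero. It defines a member of $|(11d-24)H|$; see \cite[\S11.2.1]{3264} and \cite[\S2]{bauer-rams}.

\subsection{The order of a line}

Let $P$ be a point of a line $\ell\subset X$. Choose affine coordinates centered at $P$ such that the tangent plane at $P$ is $z=0$ and $\ell$ is $x=z=0$. Near $P$ the surface is a graph
\[
z=f(x,y)=\sum_{i\geq1}x^if_i(y),\qquad f_1(0)=0.
\]
The tangent plane at $(0,y_0,0)$ is $z=f_1(y_0)x$. So $f_1$ is the local expression of the Gauss map of $X$ along $\ell$, which is a map $\ell\to\PP^1$ of degree $d-1$. Put $e_P=\ord_Pf_1$. The Riemann--Hurwitz formula gives
\begin{equation}\label{eq:RH}
\sum_{P\in\ell}(e_P-1)=2(d-2).
\end{equation}

Along $\ell$ the second fundamental form is $f_2\,dx^2+f_1'\,dx\,dy$. Put $p=-f_2/f_1'$. If $f_1'(y_0)\neq0$, the second asymptotic direction at $(0,y_0,0)$ is that of the \emph{residual line}
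\[
x\longmapsto\big(x,\ y_0+x\,p(y_0),\ x\,f_1(y_0)\big).
\]
Near such a point, the residual lines sweep out a ruled graph $z=g(x,y)=\sum x^ig_i(y)$. By Lagrange's inversion formula,
\begin{equation}\label{eq:lagrange}
g_1=f_1,\qquad g_{i+1}=\frac{(-1)^i}{i!}\big(f_1'\,p^{\,i}\big)^{(i-1)}\quad(i\geq1).
\end{equation}
In particular $g_2=f_2$, and all $g_i$ are meromorphic at $P$. As $X$ is not ruled, $f\neq g$.

\begin{definition}
The \emph{order} of $\ell$ is the least integer $k\geq3$ such that $f_k\neq g_k$. We write $N_k$ for the number of lines of order $k$ on $X$.
\end{definition}

The order is the contact order of a general residual line with $X$, so it does not depend on any choice. The lines of order $3$ are Segre's lines of the first kind. The next lemma refines the result of Bauer and Rams~\cite{bauer-rams} that all other lines are multiple components of the flecnodal divisor.

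\begin{lemma}\label{lem:flecnodal}
We have $\sum_k(k-2)N_k\leq d(11d-24)$.
\end{lemma}

\begin{proof}
Let $\ell$ have order $k$. Near a general point of $\ell$ there are two distinct holomorphic fields $u_1,u_2$ of asymptotic directions, with $u_1$ tangent to $\ell$. Up to a unit, the flecnodal equation is the product of the values of the cubic Taylor form of $f$ on $u_1$ and on $u_2$. The first factor vanishes on $\ell$.

The derivatives of $f$ and $g$ of order at most $3$ agree modulo $x^{k-3}$. Hence $u_2$ agrees modulo $x^{k-3}$ with the direction of the ruling of $g$, on which the cubic Taylor form of $g$ vanishes. So the second factor is divisible by $x^{k-3}$. Thus $\ell$ has multiplicity at least $k-2$ in the flecnodal divisor.
\end{proof}

\subsection{Valency}

\begin{definition}
The \emph{valency} $v(\ell)$ is the number of other lines on $X$ that meet $\ell$. We write $\nu_P$ for the number of those passing through $P\in\ell$.
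\end{definition}

Let $\ell$ have order $k$ and put $G=f_k-g_k$. The direction of a residual line maps isomorphically onto the fiber of the normal bundle $N_{\ell/X}$. The leading term of the equation of $X$ along the residual lines is therefore a non-zero meromorphic section of $\OO_\ell(d)\otimes N_{\ell/X}^{-k}$. Near $P$ it equals $G$ up to a unit. This line bundle has degree $d+k(d-2)$, so
\begin{equation}\label{eq:valency}
v(\ell)=d+k(d-2)+\sum_{P\in\ell}\varepsilon_P,\qquad\text{where }\ \varepsilon_P=\nu_P-\ord_PG.
\end{equation}

\begin{lemma}\label{lem:local}
Let $P$ be a point on a line $\ell$ of order $k$.
\begin{enumerate}
\item If $k=3$, then $\varepsilon_P\leq2(e_P-1)$.
\item If $k=4$ or $5$, then $\varepsilon_P\leq\frac32(e_P-1)$, unless $k=4$, $e_P=3$ and $\varepsilon_P=4$.
\item In this exceptional case exactly one other line $\ell'$ passes through $P$. It has order $3$, and its invariants at $P$ are $e'_P=2$ and $\varepsilon'_P=0$.
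\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $P$. If $e=1$, then $G$ is regular. Another line through $P$ must be the residual line, and in that case $G(0)=0$. Hence $\varepsilon\leq0$.

Assume $e\geq2$. The lines through $P$ are components of the tangent cone of the plane curve $f=0$. This cone has degree at most $e+1$ and contains $\ell$, so $\nu\leq e$.

Suppose first that $G$ is regular. Then $\varepsilon\leq e$, which suffices unless $e=2$ and $k\geq4$. In that case $f_3=\frac12(f_1'p^2)'$ is regular, and hence so are $f_1'p^2$ and $p$. Writing $f_1=cy^2+\cdots$, we find from \eqref{eq:lagrange} that the tangent cone is $cx(y-p(0)x)^2$. Thus $\varepsilon\leq\nu\leq1$.

Suppose now that $G$ has a pole. Then $p$ has a pole, say of order $j\geq1$. As $g_{k-1}=f_{k-1}$ is regular and $g_k$ is not, \eqref{eq:lagrange} gives
\begin{equation}\label{eq:pole}
\begin{gathered}
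(k-2)j\leq e-1<(k-1)j,\\
-\ord G=(k-1)j-(e-1)+(k-2).
\end{gathered}
\end{equation}
Since $\ord f_2=e-1-j$, the tangent cone has degree at most $e+1-j$. The term $xf_1$ does not contribute to it, so it is divisible by $x^2$. Therefore $\nu\leq e-1-j$, and
\[
\varepsilon\leq(k-2)(j+1)\leq\frac{j+1}{j}\,(e-1).
\]
This settles the cases $k=3$ and $j\geq2$.

If $j=1$, then \eqref{eq:pole} gives $e=k-1$ and $\varepsilon=k-1+\nu$. For $k=5$ the function $f_1'p^2$ has a simple zero, so $f_3(0)\neq0$ and the tangent cone is $x^3$. Hence $\nu=0$ and $\varepsilon=4<\frac92$. For $k=4$ we have $\nu\leq1$, and the inequality fails only if $\nu=1$.

In this last case, choose the coordinates so that $\ell'$ is $y=z=0$. Then $f$ is divisible by $xy$, and $f_1=by^3+\cdots$, $f_2=ay+\cdots$ with $ab\neq0$. The expansion $f=\sum y^i\tilde f_i(x)$ along $\ell'$ has
\[
\tilde f_1=ax^2+O(x^3),\qquad\tilde f_2=O(x^2),\qquad\tilde f_3=bx+O(x^2).
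\]
Thus $\tilde p=O(x)$ and $\tilde g_3=O(x^2)$, so $\tilde f_3-\tilde g_3$ has a simple zero at $P$. This proves (3).
\end{proof}

\begin{proposition}\label{prop:valency}
The sum of the valencies of the lines of order at most $5$ is at most
\[
(8d-14)(N_3+N_4+N_5)+(d-2)N_5.
\]
\end{proposition}

\begin{proof}
At an exceptional point, $\varepsilon_P$ exceeds $\frac32(e_P-1)$ by $1$, while $\varepsilon'_P$ is less than $2(e'_P-1)$ by $2$. No third line passes through $P$. When we sum \eqref{eq:valency} over all lines of order at most $5$, we may therefore ignore the exception. By \eqref{eq:RH}, a line of order $3$ then contributes at most $d+7(d-2)$. A line of order $k=4$ or $5$ contributes at most $d+(k+3)(d-2)$.
\end{proof}

\begin{remark}
For lines of order $3$ we recover Segre's bound $v(\ell)\leq8d-14$. It can fail for a single line of higher order, as shown by the lines of valency $19$ and $20$ on quartics \cite{64lines}; compare \cite[\S3]{veniani}. By Lemma~\ref{lem:local}, it survives on average over the lines of order at most $4$.
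\end{remark}

\section{The symmetric square}\label{sec:square}

Put $Q=T_{\PP^3}(-1)|_X$ and $E=S^2Q$. The Euler sequence gives
\[
0\to\OO_X(-1)^{4}\to\OO_X^{10}\to E\to0.
\]
Hence $E$ has rank $6$, $c_1(E)=4H$ and $\ch_2(E)=-2d$.

\begin{lemma}\label{lem:stable}
The bundles $Q$ and $E$ are slope semistable with respect to $H$.
\end{lemma}

\begin{proof}
A line bundle on $X$ with two independent sections has degree at least $d-1$, because a smooth plane section has gonality $d-1$. The Euler sequence shows that $H^0(Q^\vee)=0$ and $H^0(Q(-1))=0$.

A torsion-free quotient of $Q$ of rank one is globally generated, and it is not trivial because $H^0(Q^\vee)=0$. So it has degree at least $d-1>d/3$.

Let $M\subset Q$ be a line bundle. As $\Omega_{\PP^3}(2)$ is globally generated, $Q$ is a subbundle of $\OO_X(1)^6$, and we obtain six sections of $M^\vee(1)$. They are not all proportional, because $H^0(Q(-1))=0$. Hence $\deg M\leq1<d/3$.

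Thus $Q$ is stable. In characteristic $0$ its symmetric square is semistable \cite[Theorem~3.1.4]{HL}.
\end{proof}

The normal sequence of $X$ induces an exact sequence
\[
0\to(S^2T_X)(-2)\to E\to Q(d-1)\to0.
\]
Let $A\subset(S^2T_X)(-2)$ be the kernel of $\II$. It is saturated in $E$ and has rank $2$. Outside a finite set, $E/A$ is an extension of $Q(d-1)$ by $\OO_X(d-2)$. It follows that $\deg A=-4d(d-2)$. By Lemma~\ref{lem:stable}, a subsheaf of $E/A$ of rank $i$ has degree at most $m_i$, where
\[
m_i=i\,d\big(d-\tfrac23\big)\quad(0\leq i\leq3),\qquad m_4=4d(d-1).
\]

For a line $\ell\subset X$, the square of $T_\ell(-1)\subset Q|_\ell$ is a subbundle
\[
M_\ell\cong\OO_\ell(2)\subset E|_\ell.
\]
Since $\ell$ is asymptotic, $M_\ell$ lies in $A$ at a general point of $\ell$.

\begin{definition}
For a saturated subsheaf $F\subset E$, let $\Lambda(F)$ be the set of lines $\ell\subset X$ such that $M_\ell$ lies in $F$ at a general point of $\ell$.
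\end{definition}

\begin{proposition}\label{prop:count}
Let $F\subset E$ be saturated of rank $r$, with $1\leq r\leq5$. Put $\sigma=\frac45d(9d-16)$ and $t=\frac23rd-\deg F\geq0$. Then
\[
\deg F\leq\big(\tfrac32r-5\big)d\qquad\text{or}\qquad\#\Lambda(F)\leq\frac r6\,\sigma+2t.
\]
\end{proposition}

\begin{proof}
Note that $d(d-\frac43)\leq\sigma/6$, because $d\geq4$. We distinguish three cases according to the rank of $F_0=F\cap A$.

\emph{Rank $2$.} Then $F_0=A$, so $\deg F\leq-4d(d-2)+m_{r-2}$. The first alternative follows from $(6-r)d\geq\frac{43}3-\frac{13}6r$, which holds for $d\geq4$ and $r\leq5$.

\emph{Rank $0$.} Then $r\leq4$. The injection $F\to E/A$ drops rank along every line of $\Lambda(F)$. Comparing $F$ with its saturation in $E/A$, we get
\[
\#\Lambda(F)\leq m_r-\deg F=rd\big(d-\tfrac43\big)+t.
\]

\emph{Rank $1$.} Then $F_0$ is a line bundle, saturated in $E$. Put $\delta=-\deg F_0$. Let $z$ be the number of lines along which $F/F_0\to E/A$ drops rank. As in the previous case,
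\[
z+\delta\leq u,\qquad\text{where }\ u=m_{r-1}-\deg F.
\]
Every other line of $\Lambda(F)$ satisfies $M_\ell=F_0$ at its general point. Let $z'$ be the number of these lines.

The discriminant of $F_0\subset S^2(T_X(-1))$ is a map $F_0^{2}\to\OO_X(4-2d)$, and it vanishes on these lines. If it is not zero, then
\[
z'\leq2\delta-2d(d-2).
\]

If it is zero, then $F_0=B^2(-2)$ for a saturated line bundle $B\subset T_X$ on which $\II$ vanishes, and $\delta=2d-2\deg B$. For a local generator $\zeta$ of $B$, let $D_\zeta\zeta$ be its derivative along itself in an affine chart of $\PP^3$. It is tangent to $X$, since $\II(\zeta)=0$. Its class modulo $\zeta$ does not depend on the chart and is quadratic in $\zeta$. We obtain a map $B^2\to T_X/B$ which vanishes on the lines tangent to $B$. It is not zero, as $X$ is not covered by lines. Hence
\[
z'\leq-d(d-4)-3\deg B=\tfrac32\delta-d(d-1).
\]

In both cases,
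\[
\#\Lambda(F)\leq z+z'\leq\max\big\{2u-2d(d-2),\ \tfrac32u-d(d-1)\big\}.
\]
For $r\leq4$ the two entries are
\[
(2r-4)\,d\big(d-\tfrac43\big)+2t\qquad\text{and}\qquad\tfrac12(3r-5)d^2-2(r-1)d+\tfrac32t.
\]
Both are at most $rd(d-\frac43)+2t$. For $r=5$ they are $6d^2-\frac{32}3d+2t$ and $5d^2-10d+\frac32t$. The first equals $\frac56\sigma+2t$, and the second is smaller.
\end{proof}

\section{Proof of Theorem~\ref{thm:inequality}}\label{sec:inequality}

We use Bogomolov's theorem in the following form \cite[Theorem~7.3.3]{HL}.

\begin{theorem}[Bogomolov]\label{thm:bogomolov}
Let $\EE$ be a torsion-free sheaf of rank $r$ on a smooth complex projective surface. If $\EE$ is slope semistable with respect to a nef and big divisor, then $c_1(\EE)^2\geq2r\ch_2(\EE)$.
\end{theorem}

Let $C=\sum a_\ell\,\ell$ be as in Theorem~\ref{thm:inequality}, and put
\[
s=\sum a_\ell,\qquad w_\ell=\frac{5d}{s}\,a_\ell,\qquad W=\sum w_\ell\,\ell.
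\]
Then $\sum w_\ell=5d$. Since $s\geq\sigma\geq10d$, we have $0\leq w_\ell\leq1$.

\subsection{The modified sheaf}

We realize the fractional weights on a covering, as is customary for parabolic bundles \cite{biswas}.

Let $\rho\colon Y\to X$ be the blow-up of the points $P$ lying on at least three lines. Denote the exceptional curves by $D_P$ and the strict transforms of the lines by $\tilde\ell$. Their union has simple normal crossings. By Kawamata's covering lemma \cite[Theorem~1-1-1]{KMM}, there is a finite Galois morphism $\pi\colon Z\to Y$, with $Z$ smooth, such that $w\,\pi^*\tilde\ell$ and $w\,\pi^*D_P$ are integral divisors for each of our weights $w$. Put $\varphi=\rho\circ\pi$ and $q=\deg\pi$.

For a line $\ell$, the divisor $w_\ell\,\pi^*\tilde\ell$ is a subscheme of $\pi^*\tilde\ell$, so it maps to $\ell$. Let $R_\ell$ be the pullback of $M_\ell^\vee$ to this divisor. It is a quotient of $\varphi^*E^\vee$.

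For a blown-up point $P$, number the lines $\ell_1,\dots,\ell_\mu$ through $P$ so that their weights satisfy $w_1\geq\dots\geq w_\mu$. Let $v_i$ generate the fiber of $M_{\ell_i}$ at $P$. The $v_i$ are squares of pairwise non-proportional vectors of the tangent plane. So $v_1,v_2,v_3$ are independent, and every $v_i$ lies in their span. On $\pi^*D_P$ the bundle $\varphi^*E$ is the pullback of the fiber of $E$ at $P$. Evaluation at $v_1,v_2,v_3$ thus defines a surjection of $\varphi^*E^\vee$ onto
\[
R_P=\bigoplus_{j=1}^3\OO_{w_j\pi^*D_P}.
\]

Define $\EE$ and $\mathcal T$ by the exact sequence
\begin{equation}\label{eq:sequence}
0\to\EE\to\varphi^*E^\vee\to\bigoplus_\ell R_\ell\oplus\bigoplus_PR_P\to\mathcal T\to0.
\end{equation}
The supports of the summands meet in finitely many points, so $\mathcal T$ has finite length. The sheaf $\EE$ is torsion-free of rank $6$ and invariant under the Galois group.

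\begin{lemma}\label{lem:chern}
We have
\[
c_1(\EE)^2\leq q\,(56d+W^2),\qquad2\ch_2(\EE)\geq q\Big(16d-(d-2)\sum w_\ell^2\Big).
\]
\end{lemma}

\begin{proof}
The class $-c_1(\EE)$ is the pullback of a class $\rho^*(4H+W)+\sum b_PD_P$ with rational $b_P$. Its square is at most $q(4H+W)^2=q(56d+W^2)$.

Next we bound the length of $\mathcal T$ from below. Fix $P$, and put $u_i=w_i$ for $i\leq3$ and $u_i=w_3$ for $i>3$. Let $S_i$ be the scheme-theoretic intersection of $w_i\pi^*\tilde\ell_i$ and $u_i\pi^*D_P$. It has length $qw_iu_i$.

Write $v_i=\sum_{j\leq3}c_jv_j$. We have $u_i\leq w_j$ whenever $c_j\neq0$. Hence
\[
R_{\ell_i}\oplus R_P\to\OO_{S_i},\qquad(\lambda;r_1,r_2,r_3)\mapsto\lambda(v_i)-\sum c_jr_j
\]
is a well-defined surjection which kills the image of $\varphi^*E^\vee$. The schemes $S_i$ are pairwise disjoint. So $\mathcal T$ has length at least $q\sum_P\sum_iw_iu_i$.

A line bundle of degree $b$ on an effective divisor $D$ has $\ch_2=b-D^2/2$. Therefore \eqref{eq:sequence} gives
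\[
\frac{2\ch_2(\EE)}{q}\geq-4d+\sum_\ell\big(4w_\ell+w_\ell^2\,\tilde\ell^{\,2}\big)+\sum_P\Big(2\sum_iw_iu_i-\sum_{j\leq3}w_j^2\Big).
\]
Here $\tilde\ell^{\,2}$ is $2-d$ minus the number of blown-up points on $\ell$. The right-hand side thus equals
\[
16d-(d-2)\sum_\ell w_\ell^2+\sum_P\sum_{i>3}w_i(2w_3-w_i),
\]
and the last sum is non-negative.
\end{proof}

\subsection{Semistability}

\begin{lemma}\label{lem:semistable}
The sheaf $\EE$ is slope semistable with respect to $\varphi^*H$.
\end{lemma}

\begin{proof}
The slope of $\EE$ is $-\frac32qd$. If $\EE$ is unstable, its maximal destabilizing subsheaf is unique, hence Galois invariant. At the generic point it is then the pullback of the annihilator of a saturated subsheaf $F\subset E$, of some rank $r$ with $1\leq r\leq5$.

Away from the preimage of a finite subset of $X$, the corresponding quotient of $\EE$ is its image in $\varphi^*F^\vee$. Consider this image over a general point of a line $\ell$. If $\ell\notin\Lambda(F)$, the annihilator of $F$ surjects onto $M_\ell^\vee$, so the image is all of $\varphi^*F^\vee$. If $\ell\in\Lambda(F)$, the map to $R_\ell$ factors through $\varphi^*F^\vee$, and the image is the kernel of $\varphi^*F^\vee\to R_\ell$.

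Curves contracted by $\varphi$ have degree $0$. Hence the quotient has degree $-q\big(\deg F+\sum_{\ell\in\Lambda(F)}w_\ell\big)$, and it suffices to prove that
\begin{equation}\label{eq:stability}
\deg F+\sum_{\ell\in\Lambda(F)}w_\ell\leq\tfrac32rd.
\end{equation}

Under the first alternative of Proposition~\ref{prop:count}, this follows from $\sum w_\ell=5d$. Under the second, the inequalities $a_\ell\leq1$ and $s\geq\sigma\geq10d$ give
\[
\sum_{\ell\in\Lambda(F)}w_\ell\leq\frac{5d}{s}\Big(\frac r6\,\sigma+2t\Big)\leq\tfrac56rd+t.
\]
Since $\deg F=\frac23rd-t$, we obtain \eqref{eq:stability}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Theorem~\ref{thm:bogomolov}, together with Lemmas \ref{lem:chern} and \ref{lem:semistable}, yields
\[
56d+W^2\geq6\Big(16d-(d-2)\sum w_\ell^2\Big).
\]
Equivalently, $W^2+6(d-2)\sum w_\ell^2\geq40d$. Substituting $w_\ell=5da_\ell/s$ gives the assertion.
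\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Put $N=\Phi(X)$ and $\beta=\frac58d(13d-24)$, and let $n$ be the number of lines of order at least $6$. Proposition~\ref{prop:valency} does not control the valency of these $n$ lines. We give them weight $\frac12$, so that their intersections with the other lines are absorbed by the valencies of the latter.

\begin{proposition}\label{prop:final}
If $N-n/2\geq\sigma$, then
\[
(N-\beta)(N-n)\leq\frac5{16}\,d(d-2)\,(2N_5+3n).
\]
\end{proposition}

\begin{proof}
Let $C'$ be the sum of the lines of order at most $5$, and $C''$ the sum of the others. We apply Theorem~\ref{thm:inequality} to $C=C'+\frac12C''$. We have
\[
C^2=C'\cdot(C'+C'')+\tfrac14(C'')^2.
\]
Every line satisfies $\ell\cdot(C'+C'')=v(\ell)-(d-2)$. So Proposition~\ref{prop:valency} gives
\[
C'\cdot(C'+C'')\leq(7d-12)(N-n)+(d-2)N_5.
\]
By the Hodge index theorem, $(C'')^2\leq n^2/d$. Finally, $\sum a_\ell^2=N-n+n/4$. Therefore
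\[
\Big(N-\frac n2\Big)^2\leq\beta(N-n)+\frac58d(d-2)\Big(N_5+\frac32n\Big)+\frac5{32}n^2.
\]
The left-hand side equals $N(N-n)+n^2/4$, and $\frac14>\frac5{32}$.
\end{proof}

Since $\sigma<\beta$, we get a better bound in the absence of lines of high order.

\begin{corollary}
If all lines on $X$ have order at most $4$, for instance if they are all of the first kind, then $\Phi(X)\leq\frac58d(13d-24)$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that
\[
N\geq\frac{d(33d-61)}4=\beta+\frac{d(d-2)}8.
\]
Put $R=d(11d-24)-N$, so that $R\leq d(11d-35)/4$. Lemma~\ref{lem:flecnodal} gives $2N_5+3n\leq R$. In particular,
\[
N-\frac n2\geq N-\frac R6\geq\frac{d(187d-331)}{24}\geq\sigma.
\]
So Proposition~\ref{prop:final} applies. As $N-\beta\geq d(d-2)/8$, it yields $N-n\leq\frac52R$. Together with $n\leq R/3$, this gives $N\leq\frac{17}6R$. Hence
\[
6(33d-61)\leq17(11d-35),
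\]
that is, $11d+229\leq0$, which is absurd.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bauer-rams} T.~Bauer, S.~Rams, \emph{Counting lines on projective surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 24 (2023), 1285--1299.

\bibitem{biswas} I.~Biswas, \emph{Parabolic bundles as orbifold bundles}, Duke Math. J. 88 (1997), 305--325.

\bibitem{boissiere-sarti} S.~Boissi\`ere, A.~Sarti, \emph{Counting lines on surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 6 (2007), 39--52.

\bibitem{3264} D.~Eisenbud, J.~Harris, \emph{3264 and all that}, Cambridge University Press, 2016.

\bibitem{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KMM} Y.~Kawamata, K.~Matsuda, K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987), 283--360.

\bibitem{miyaoka} Y.~Miyaoka, \emph{Counting lines and conics on a surface}, Publ. Res. Inst. Math. Sci. 45 (2009), 919--923.

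\bibitem{panov} D.~Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol. 13 (2009), 2205--2252.

\bibitem{64lines} S.~Rams, M.~Sch\"utt, \emph{64 lines on smooth quartic surfaces}, Math. Ann. 362 (2015), 679--698.

\bibitem{quintics} S.~Rams, M.~Sch\"utt, \emph{Counting lines on surfaces, especially quintics}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 20 (2020), 859--890.

\bibitem{segre} B.~Segre, \emph{The maximum number of lines lying on a quartic surface}, Quart. J. Math. Oxford Ser. 14 (1943), 86--96.

\bibitem{veniani} D.~C.~Veniani, \emph{Lines on K3 quartic surfaces in characteristic 2}, Q. J. Math. 68 (2017), 551--581.

\bibitem{yu-zhu} X.~Yu, Z.~Zhu, \emph{A smooth quintic surface with 85 lines and Picard number 43}, arXiv:2609.26862.

\end{thebibliography}

\end{document}
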